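\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{addendum}[theorem]{Addendum}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Isom}{{\rm Isom}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}

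\title[An intrinsic characterization of Shimura varieties]{Totally geodesic submanifolds of K\"ahler--Einstein manifolds and an intrinsic characterization of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler--Einstein manifold with non-positive Einstein constant and with irreducible universal covering. We show that $X$ is locally symmetric as soon as some open subset is covered by germs of totally geodesic complex submanifolds of positive dimension and codimension. The germs may have any dimension and any induced metric, they need not close up, and there is no condition on the sectional curvature of $X$.

This gives a geometric Andr\'e--Oort theorem which needs neither an ambient Shimura variety nor a variation of Hodge structures: if the canonical sheaf of $X$ is ample and if the totally geodesic subvarieties are dense in the usual topology, then $X$ is a Shimura variety. For Einstein constant zero it follows that no totally geodesic germ passes through a general point.
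\end{abstract}
\maketitle

\tableofcontents

Let $X$ be a complex projective manifold of dimension $n$ with ample canonical sheaf $K_X$. We would like to recognize from the geometry of $X$ whether it is a Shimura variety. By this we mean the quotient of a bounded symmetric domain by an arithmetic group, and as in \cite{MVZ12} we impose no congruence condition.

Viehweg and Zuo \cite{VZ04}, for curves, and M\"oller, Viehweg and Zuo \cite{MVZ12}, in any dimension, answered this question for the base of a family of abelian varieties. They impose numerical conditions on the Hodge bundles, deduce that the base is totally geodesic in the moduli space, and apply a theorem of Moonen \cite{Mo98}. A second kind of answer is given by the geometric part of the Andr\'e--Oort conjecture, which recognizes a Shimura variety by its many positive dimensional special subvarieties (see \cite{CU05}, \cite{BKU24}, and \cite{MSVZ09} for a numerical version). In both cases a variation of Hodge structures on $X$ has to be given in advance.

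There is one structure which $X$ always carries, namely its K\"ahler--Einstein metric (\cite{Au78}, \cite{Ya78}). In \cite{MVZ12} it serves to decompose $\Omega^1_X$ into stable sheaves. On a Shimura variety it is the locally symmetric metric, and its totally geodesic subvarieties are the weakly special ones. So this metric provides a notion of weakly special subvariety on every $X$, and one may ask whether the Andr\'e--Oort principle holds in this generality. In this article we show that it does, if density is understood in the usual topology. In fact germs of submanifolds are enough to force local symmetry.

Our method also covers Ricci flat metrics, so we work in the following setting.

\begin{assumptions}\label{ass}
$X$ is a compact connected K\"ahler manifold of dimension $n\geq 2$, with metric $g$, K\"ahler form $\omega$ and Ricci form $\rho_X$, such that
\begin{enumerate}
\item[$\bullet$] $\rho_X=\lambda\cdot\omega$ for a constant $\lambda\leq 0$.
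\end{enumerate}
\end{assumptions}

We write $\tX$ for the universal covering, and we call it {\em irreducible} if it is not a Riemannian product. For $\lambda<0$ this is equivalent to the stability of $\Omega^1_X$, with respect to the canonical polarization, on all finite \'etale coverings of $X$.

\begin{definition}\label{defgeod}
A {\em geodesic germ} is a germ of a totally geodesic complex submanifold of $X$ of some dimension $k$ with $0<k<n$. A {\em geodesic subvariety} is an irreducible closed subvariety whose germs at smooth points are geodesic germs. We denote by $\Sigma_k\subset X$ the set of points lying on a geodesic germ of dimension $k$, and we put $\Sigma=\Sigma(X)=\bigcup_k\Sigma_k$.
\end{definition}

The sets $\Sigma_k$ are compact and subanalytic, by Lemma~\ref{analytic}. For locally symmetric varieties the following is well known.

\begin{proposition}\label{easy}
Assume that $\tX$ is a bounded symmetric domain.
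\begin{enumerate}
\item[i.] One has $\Sigma=X$.
\item[ii.] If $X$ is a Shimura variety containing one geodesic subvariety, then the union of the geodesic subvarieties is dense.
\end{enumerate}
\end{proposition}

Products give a second, trivial source of geodesic germs. Most of this article is devoted to showing that there is no other source, in the absence of continuous symmetries.

\begin{theorem}\label{splitting}
Under the Assumptions~\ref{ass} suppose that $\Isom(\tX)$ is discrete and that $\Sigma_k$ has an interior point. Then $\tX$ is a product of two K\"ahler manifolds of dimensions $k$ and $n-k$.
\end{theorem}

Together with the theorem of Nadel and Frankel (\cite{Na90}, \cite{Fr95}) on the automorphisms of $\tX$, this gives the main result.

\begin{theorem}\label{main}
Under the Assumptions~\ref{ass} suppose that $\tX$ is irreducible. Then the following conditions are equivalent:
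\begin{enumerate}
\item[a.] $\tX$ is a bounded symmetric domain.
\item[b.] Some non-empty open subset of $X$ is covered by geodesic germs.
\end{enumerate}
If they fail, all geodesic germs lie in one compact subanalytic subset of real dimension at most $2n-1$.
\end{theorem}

\begin{corollary}\label{shimura}
Let $X$ be a projective manifold of dimension $n\geq 2$ with $K_X$ ample and $\tX$ irreducible, endowed with its K\"ahler--Einstein metric. Then the following conditions are equivalent:
\begin{enumerate}
\item[a.] $X$ is a Shimura variety and it contains a geodesic subvariety.
\item[b.] The union of the geodesic subvarieties is dense in the usual topology.
\item[c.] The closure of this union has Hausdorff dimension larger than $2n-1$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cy}
Let $X$ be a compact K\"ahler manifold with holonomy group ${\rm SU}(n)$, $n\geq 2$, or ${\rm Sp}(n/2)$. Then there is a dense open subset of $X$ through which no geodesic germ passes.
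\end{corollary}

The reducible case presents nothing new.

\begin{addendum}\label{reducible}
Assume that $K_X$ is ample. After replacing $X$ by a finite \'etale covering one has $X=X_0\times X_1\times\cdots\times X_s$, where $X_0$ is locally symmetric and where $\tX_1,\ldots,\tX_s$ are irreducible with discrete isometry group. Outside a nowhere dense compact subanalytic subset, each geodesic germ is a product $Z_0\times Z_1\times\cdots\times Z_s$ with $Z_0$ totally geodesic in $X_0$ and with $Z_i$ either a point or open in $X_i$, for $i\geq 1$.
\end{addendum}

Let us compare this with earlier work on totally geodesic submanifolds. Bader, Fisher, Miller and Stover \cite{BFMS23} and Baldi and Ullmo \cite{BU23} proved that a ball quotient with infinitely many maximal geodesic subvarieties is arithmetic. There local symmetry is a hypothesis, and we use their theorem to pass from Theorem~\ref{main} to Corollary~\ref{shimura}. The closest result in variable curvature is due to Filip, Fisher and Lowe \cite{FFL24}: a closed real analytic manifold of negative sectional curvature and of dimension at least three with infinitely many closed totally geodesic real hypersurfaces is hyperbolic. From their article we take the idea of studying the analytic set of all tangent planes of totally geodesic germs. Their proof continues with the dynamics of the Anosov geodesic flow, which is not available here. For the Weil--Petersson metric on moduli spaces of curves a finiteness theorem was recently obtained in \cite{HLZZ26}, by methods from Teichm\"uller theory.

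The proof of Theorem~\ref{splitting} runs as follows. In Section~\ref{def} we arrange the germs in a family $\varphi_t:Z\to X$ of immersions of one complete manifold $Z$. The normal spaces define Hodge structures of weight one on the tangent space of the parameter space, with a polarization which may depend on $z\in Z$. By Section~\ref{kill} this dependence is confined to a finite dimensional space of functions. In Section~\ref{alg} we deduce from the Einstein equation that the Hodge structures, and with them the whole metric, are algebraic over the field generated by functions of $z$ alone and of $t$ alone. If $\Isom(\tX)$ is discrete, curvature invariants give local coordinates on $X$, and the maps $t\mapsto\varphi_t(z)$ turn out to have bounded complexity, hence bounded volume, uniformly in $z$ (Section~\ref{bound}). In Section~\ref{higgs} this bound is used twice. It shows that the polarization is constant, so that one has a variation of Hodge structures on $Z$, and then that the Higgs field of this variation is zero. The remaining statements are proved in Section~\ref{proofs}, and Section~\ref{ex} shows that none of the Assumptions~\ref{ass} on compactness and on the Ricci form can be omitted.

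Two questions remain open. We do not know to what extent Zariski density suffices in Corollary~\ref{shimura}. And, in contrast to \cite{MVZ12}, we do not treat quasi-projective varieties.

\section{Totally geodesic submanifolds and their deformations}\label{def}

We keep the Assumptions~\ref{ass}, fix $0<k<n$ and put $r=n-k$. The word `analytic' will mean real analytic. By elliptic regularity for the Monge--Amp\`ere equation, $g$ is analytic in holomorphic coordinates. We identify the real tangent bundle of a complex manifold with the holomorphic one. Recall that an isometry between connected open subsets of two complete, simply connected, analytic Riemannian manifolds extends to a global isometry \cite[VI.6]{KN63}.

Let $\sS\subset\Gr_k(T_X)$ be the set of tangent planes of geodesic germs of dimension $k$. Its image in $X$ is $\Sigma_k$.

\begin{lemma}\label{analytic} \
\begin{enumerate}
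\item[i.] $\sS$ is the zero set of an analytic function on $\Gr_k(T_X)$.
\item[ii.] For $P\in\sS$ there are a complete simply connected K\"ahler manifold $Z$, a point $o\in Z$, and a totally geodesic holomorphic isometric immersion $Z\to X$ mapping $T_oZ$ to $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\epsilon$ smaller than the injectivity radius. A connected totally geodesic submanifold is complex if one of its tangent spaces is. So by analyticity $P\in\sS$ if and only if the second fundamental form of $\exp\{v\in P;\ |v|<\epsilon\}$ vanishes. The integral over $v$ of the square of its norm is an analytic function of $P$.

Consider the distribution on $\Gr_k(T_X)$ whose value at $P$ is the horizontal lift of $P$. Its integral manifolds are the lifts of totally geodesic submanifolds, so $\sS$ is a disjoint union of maximal integral manifolds. For $P\in \sS$ and $v\in P$ the parallel translate of $P$ along $\exp(\tau v)$ lies in $\sS$ for small $\tau$, hence by i) for all $\tau$. So the maximal integral manifold through $P$ is geodesically complete, and we take its universal covering.
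\end{proof}

We call $(Z,o)$ the {\em leaf} of $P$. The next lemma is familiar from the theory of totally geodesic foliations (see \cite{BH83}).

\begin{lemma}\label{transport}
Let $P_\tau$, $0\leq\tau\leq1$, be a smooth path in $\sS$ whose image in $X$ has length $L$, and let $(Z_\tau,o_\tau)$ be the leaves. Then there is a holomorphic isometry $h:Z_0\to Z_1$ with $\dist(h(o_0),o_1)\leq L+1$.
\end{lemma}
\begin{proof}
Choose unitary frames $u_\tau:\C^k\to P_\tau$ and put $\psi_\tau(v)=\exp(u_\tau v)$, so that $v$ is a normal coordinate on $Z_\tau$. Write the tangential part of $\partial_\tau\psi_\tau$ as $d\psi_\tau(Y_\tau)$, and let $h_\tau$ be the local flow of $-Y_\tau$ with $h_0={\rm id}$. The velocity of $\psi_\tau\circ h_\tau$ is normal. Since the second fundamental form is zero, $(\psi_\tau\circ h_\tau)^*g$ is independent of $\tau$. By Cartan's formula the same holds for the pullback of $\omega$, because tangent and normal vectors are orthogonal for $\omega$. So for small $\tau$ the germ $h_\tau$ extends to a holomorphic isometry $Z_0\to Z_\tau$.

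The norm of $Y_\tau(0)$ is at most the speed of the path in $X$. Hence over an interval of length $\delta$ the base point is displaced by at most the length of the corresponding arc, plus $O(\delta^2)$. It remains to subdivide $[0,1]$ and to compose.
\end{proof}

By the uniformization theorem \cite[Theorem 0.1]{BM88}, $\sS$ is the image of a compact analytic manifold $\hat\sS$, possibly disconnected, under an analytic map.

\begin{corollary}\label{cocompact}
The group $G$ of holomorphic isometries of a leaf $Z$ acts cocompactly on $Z$.
\end{corollary}
\begin{proof}
Using $\hat\sS$, any two points in the same component of $\sS$ can be joined by a bounded number of smooth paths of bounded length. For $z\in Z$, both $(Z,o)$ and $(Z,z)$ are leaves of points in one component. By Lemma~\ref{transport} the distance from $z$ to $G\cdot o$ is bounded.
\end{proof}

\begin{lemma}\label{family}
If $\Sigma_k$ has an interior point, there are a leaf $(Z,o)$, a ball $T\subset\R^{2r}$ around $0$, and an analytic map
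$$
\varphi:Z\times T\longrightarrow X,
$$
such that each $\varphi_t=\varphi(\,\cdot\,,t)$ is a totally geodesic holomorphic isometric immersion, and such that $\varphi$ is a local diffeomorphism at $(o,0)$.
\end{lemma}
\begin{proof}
By Sard's theorem $\hat\sS\to X$ is a submersion at some point. So $\sS\to X$ has an analytic section over an open set. Restricting it to a transversal of one of its planes we get an analytic family $P_t\in\sS$, $t\in T$. Choose analytic unitary frames and define $\psi_t$ as above. The construction in Lemma~\ref{transport}, applied to the segments from $0$ to $t$, gives for small $t$ germs of holomorphic isometries $h_t$, depending analytically on $t$. Then $\psi_t\circ h_t$ extends to an immersion $\varphi_t$ of the leaf $Z$ of $P_0$, and $\varphi$ is a local diffeomorphism at $(o,0)$. The formula $\varphi_t(\exp_zv)=\exp(d\varphi_t(v))$ propagates analyticity from $\{o\}\times T$ to $Z\times T$.
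\end{proof}

We fix such a family until the end of Section~\ref{higgs}, and we shrink $T$ whenever it is convenient.

\section{Killing potentials and the normal symplectic form}\label{kill}

Let $N_t$ be the normal bundle of $\varphi_t$. The orthogonal decomposition $\varphi_t^*T_X=T_Z\oplus N_t$ is parallel, hence holomorphic. For $\partial_i=\partial/\partial t_i$ write accordingly
\begin{equation}\label{decomp}
\partial_i\varphi=\xi_i+s_i,\qquad i=1,\ldots,2r.
\end{equation}
All $\varphi_t$ are holomorphic, so $\xi_i=\xi_i(t)$ and $s_i=s_i(t)$ are holomorphic sections of $T_Z$ and of $N_t$. Differentiating $\varphi_t^*g=g_Z$ one finds that $\xi_i(t)$ belongs to the Lie algebra $\fk$ of holomorphic Killing fields on $Z$. Let
$$
\sP=\{f:Z\to\R;\ df=\omega_Z(\xi,\,\cdot\,)\mbox{ for some }\xi\in\fk\}
$$
be the space of {\em Killing potentials}. It is finite dimensional and $G$-invariant, and its elements are analytic. Define
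$$
F_{ij}=\omega(s_i,s_j)\mbox{ \ \ and \ \ }F=\sum_{i<j}F_{ij}\,dt_i\wedge dt_j .
$$

\begin{lemma}\label{potential}
For each $t$ the function $F_{ij}(\,\cdot\,,t)$ lies in $\sP$.
\end{lemma}
\begin{proof}
With $\alpha_i=\omega_Z(\xi_i,\,\cdot\,)$ one has
$$
\varphi^*\omega=\omega_Z+\sum_i dt_i\wedge\alpha_i+\sum_{i<j}\big(\omega_Z(\xi_i,\xi_j)+F_{ij}\big)\,dt_i\wedge dt_j .
$$
This form is closed, hence
$$
d_Z\big(\omega_Z(\xi_i,\xi_j)+F_{ij}\big)=\omega_Z(\partial_j\xi_i-\partial_i\xi_j,\,\cdot\,).
$$
Here $\partial_j\xi_i-\partial_i\xi_j\in\fk$, and $\omega_Z(\xi_i,\xi_j)$ is, up to sign, a potential of $[\xi_i,\xi_j]\in\fk$.
\end{proof}

Expanding in bases of $\sP$ and $\fk$, we see that $F_{ij}$ and the components of $\xi_i$ are finite sums of products $a(z)\cdot c(t)$ of analytic functions.

\section{The Einstein equation and algebraicity of the normal Hodge structure}\label{alg}

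Let $U\subset Z$ be a small coordinate ball around $o$. We may assume that $\varphi$ embeds $U\times T$ in a coordinate ball of $X$. Let $\sM$ be the field of fractions of the ring of complex valued analytic functions on $U\times T$, and let $\sK\subset\sM$ be the subfield generated by the analytic functions of $z$ alone and by those of $t$ alone. The coefficients of $F$ lie in $\sK$.

For $(z,t)\in U\times T$ the map $c\mapsto s(c)=\sum c_is_i$ identifies $\R^{2r}$ with the normal space. This defines a complex structure $J(z,t)$ on $\R^{2r}$, or equivalently a Hodge structure of weight one, polarized by $F(z,t)$. It is determined by the line of $(r,0)$-forms in $\bigwedge^r(\C^{2r})^\vee$.

\begin{lemma}\label{ma}
There is an analytic map $e:U\times T\to\bigwedge^r(\C^{2r})^\vee$, holomorphic in $z$, which generates the line of $(r,0)$-forms and has the following property. For each fixed $w\in U$ the coefficient of
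$$
(z,t)\longmapsto e(z,t)\wedge\overline{e(w,t)}
$$
belongs to $\sK$.
\end{lemma}
\begin{proof}
Write $\omega=\ddbar\,\Phi$ on the coordinate ball of $X$. By the Einstein equation there is a holomorphic volume form $\Omega$ with $|\Omega|^2=\exp(\lambda\Phi)$. The function $\Phi\circ\varphi_t-\Phi\circ\varphi_0$ is pluriharmonic, so it equals $a+\bar a$ with $a(z,t)$ analytic and holomorphic in $z$. Put
$$
e(c_1,\ldots,c_r)=\exp(-\lambda a)\cdot\Omega\Big(\frac{\partial\varphi}{\partial z_1},\ldots,\frac{\partial\varphi}{\partial z_k},s(c_1),\ldots,s(c_r)\Big).
$$
This is a nowhere vanishing $(r,0)$-form, holomorphic in $z$. The square of its norm is $\exp(\lambda\Phi\circ\varphi_0)$ times the volume density of $Z$, which does not depend on $t$. Therefore
$$
e(z,t)\wedge\overline{e(z,t)}=\gamma(z)\cdot F(z,t)^r
$$
for an analytic function $\gamma$. By Lemma~\ref{potential} the coefficient of the right hand side is a finite sum $\sum_m q_m(z,\bar z)\,c_m(t)$. For $U$ small enough the $q_m$ extend to functions $q_m(z,\bar w)$, holomorphic in $z$ and in $\bar w$. Then $e(z,t)\wedge\overline{e(w,t)}$ has the coefficient $\sum_m q_m(z,\bar w)\,c_m(t)$, since both expressions are holomorphic in $(z,\bar w)$ and agree for $z=w$.
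\end{proof}

The use of polarized identities goes back to Calabi \cite{Ca53}. Clozel and Ullmo \cite{CU03} and Mok \cite{Mk12} derived from such identities the algebraicity of holomorphic isometries between bounded symmetric domains. The next proposition is in the same spirit, with $\sK$ in place of a field of rational functions.

\begin{proposition}\label{algebraic}
The coordinates of $e$ are algebraic over $\sK$.
\end{proposition}
\begin{proof}
Let $\sL\subset\sM$ be the field which they generate over $\sK$. It is sufficient to show that each $\sK$-derivation $D:\sL\to\sL$ is zero. Choose an analytic function $b\neq0$ such that $v=b\cdot De$ is analytic.

\begin{claim}\label{null}
At each point of $U\times T$ one has $v\wedge\bar e=0$ and $v\wedge\bar v=0$.
\end{claim}
\begin{proof}
Fix $w\in U$. The coordinates of $\overline{e(w,t)}$ are functions of $t$, hence lie in $\sK$. So Lemma~\ref{ma} gives
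$$
v(z,t)\wedge\overline{e(w,t)}=0\mbox{ \ \ for all }z,w\in U\mbox{ and }t\in T.
$$
Take complex conjugates and exchange the names of $z$ and $w$. For fixed $w$ the resulting equation $\overline{v(w,t)}\wedge e(z,t)=0$ is again a linear relation between the coordinates of $e$ with coefficients in $\sK$. Applying $D$ a second time one finds $\overline{v(w,t)}\wedge v(z,t)=0$. Now put $w=z$.
\end{proof}

The form $e$ is decomposable, and $F\wedge e=0$ for reasons of type. These are polynomial conditions with coefficients in $\sK$. Hence at each point $v$ is tangent to the cone of decomposable forms, and $F\wedge v=0$. Let $\theta_1,\ldots,\theta_r$ be a unitary basis of $(1,0)$-forms at this point, and let $\iota_p$ be the contraction with the $p$-th vector of the dual basis. Then
$$
v=c\cdot e+\sum_{p,q}A_{pq}\,\bar\theta_q\wedge\iota_pe
$$
for complex numbers $c$ and $A_{pq}$. Since $F$ is a multiple of $\sum\theta_p\wedge\bar\theta_p$, the equation $F\wedge v=0$ says that $A$ is symmetric. The first equation in Claim~\ref{null} gives $c=0$, and the second one reads
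$$
0=v\wedge\bar v=-\sum_{p,q}A_{pq}\overline{A_{qp}}\cdot e\wedge\bar e=-\sum_{p,q}|A_{pq}|^2\cdot e\wedge\bar e .
$$
So $v=0$ and $D=0$.
\end{proof}

A {\em curvature invariant} is a function on $X$ obtained as a complete contraction of a tensor product of covariant derivatives $\nabla^jR$, $j\geq 0$, of the curvature tensor.

\begin{corollary}\label{degree}
For each curvature invariant $I$ there are an integer $d$ and linearly independent analytic functions $c_1,\ldots,c_m:T\to\R$ with the following property. For every $z\in Z$ there are real numbers $a_{jl}$, not all zero, such that
$$
\sum_{j=0}^d\sum_{l=1}^m a_{jl}\cdot c_l(t)\cdot I(\varphi(z,t))^j=0\mbox{ \ \ for all }t\in T.
$$
\end{corollary}
\begin{proof}
The algebraic closure $\sK'$ of $\sK$ in $\sM$ is stable under complex conjugation and under partial derivatives, since $\sK$ is. The matrix of $J$ is a rational function of $e$ and $\bar e$, so its entries lie in $\sK'$. By (\ref{decomp}) the square of the length of a tangent vector $(y,c)$ for $\varphi^*g$ is
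$$
\big|y+\textstyle\sum c_i\xi_i\big|^2_{g_Z}+F(c,Jc).
$$
Hence the coefficients of $\varphi^*g$ lie in $\sK'$, and so does $I\circ\varphi$. Clearing denominators and taking the real or the imaginary part, one obtains a non-trivial relation
$$
\sum_{j,l}a_{jl}(z)\,c_l(t)\,I(\varphi(z,t))^j=0
$$
on $U\times T$, with real coefficients and with linearly independent $c_l$. So the functions $c_l\cdot I(\varphi(z,\cdot))^j$ on $T$ are linearly dependent for $z$ in a non-empty open subset of $U$. Linear dependence means the vanishing of all determinants formed by their values at $m(d+1)$ points of $T$. These determinants are analytic functions on $Z$, hence they vanish everywhere.
\end{proof}

\section{Curvature invariants and bounds for Jacobi fields}\label{bound}

In this section and in the next one we assume that $\Isom(\tX)$ is discrete. The following lemma is a form of Singer's theorem (\cite{Si60}, see also \cite{CO09}).

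\begin{lemma}\label{singer}
There are curvature invariants $I_1,\ldots,I_{2n}$ whose differentials are linearly independent on the complement $X^0$ of a proper analytic subset of $X$.
\end{lemma}
\begin{proof}
Let $m$ be the maximal dimension, over all points of $X$, of the span of the differentials of the curvature invariants. Assume that $m<2n$. Near a point where the maximum is attained by $I_1,\ldots,I_m$, all curvature invariants are constant on the level sets of $(I_1,\ldots,I_m)$. So they are all constant on some arc.

Let $x$ and $y$ be points of this arc. Invariant polynomials separate the orbits of the orthogonal group, and by Weyl's theorem they are spanned by complete contractions. Hence for each $j$ some linear isometry $T_xX\to T_yX$ respects $R,\ldots,\nabla^jR$. By compactness one such isometry works for all $j$. As $g$ is analytic, it is the differential of a local isometry \cite[VI.7]{KN63}, and the latter extends to $\tX$. So $\Isom(\tX)$ has an uncountable orbit, a contradiction.
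\end{proof}

\begin{proposition}\label{volume}
After shrinking $T$, there is a constant $C$ such that for all $z\in Z$ and all $i_1<\cdots<i_j$ one has
$$
\int_T\big|\partial_{i_1}\varphi\wedge\cdots\wedge\partial_{i_j}\varphi\big|(z,t)\,dt\leq C,
$$
where the wedge product is taken over $\R$.
\end{proposition}
\begin{proof}
Apply Corollary~\ref{degree} to each $I_\nu$, and then replace $T$ by a relatively compact ball. We obtain polynomials
$$
p_\nu(a,t,y)=\sum_{j,l}a^\nu_{jl}\,c^\nu_l(t)\,y^j,\qquad\nu=1,\ldots,2n,
$$
in one variable $y$, where we let $a=(a^1,\ldots,a^{2n})$ run through a product of unit spheres. Define
$$
Y_a=\big\{(t,x)\in T\times X^0;\ p_\nu(a,t,\,\cdot\,)\not\equiv0\mbox{ and }p_\nu(a,t,I_\nu(x))=0\mbox{ for all }\nu\big\}.
$$
For fixed $t$ the map $(I_1,\ldots,I_{2n})$ takes only finitely many values on the fibre of $Y_a$, so this fibre is discrete in $X^0$. Hence $\dim Y_a\leq 2r$. The $Y_a$ are the fibres of a relatively compact semianalytic set. By Gabrielov's uniform bound for the number of components and by the Cauchy--Crofton formula, their $2r$-dimensional volumes are bounded by a constant $C$ (see \cite[Chapter 5]{YC04}).

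The set $\varphi^{-1}(X\setminus X^0)$ is a proper analytic subset of $Z\times T$. So for $z$ in a dense subset of $Z$ one has $\varphi(z,t)\in X^0$ for almost all $t$. Given such a $z$, choose $a$ by Corollary~\ref{degree}. Since the $c^\nu_l$ are linearly independent, $p_\nu(a,t,\cdot)\not\equiv0$ for almost all $t$. Thus, up to a set of measure zero, the graph of $\varphi(z,\cdot)$ lies in $Y_a$, and its volume is at most $C$. The square of the volume density of the graph is the sum of the squares of all the integrands in the proposition, plus one. This proves the inequality for a dense set of $z$, and by continuity for all $z$.
\end{proof}

\section{Vanishing of the Higgs field and splitting of the tangent bundle}\label{higgs}

The sign of $\lambda$ enters the proof of Theorem~\ref{splitting} only through the next lemma.

\begin{lemma}\label{liouville}
Every bounded function in $\sP$ is constant.
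\end{lemma}
\begin{proof}
The bounded Killing potentials form a finite dimensional space on which $G$ preserves the supremum norm. By Corollary~\ref{cocompact} they have bounded gradients.

Assume that one of them, say $f$, is not constant. Choose $h_m\in G$ and a convergent sequence $y_m\to y$ with $f(h_my_m)\to\sup f$. A subsequence of the $f\circ h_m$ converges uniformly to a non-constant bounded Killing potential. Replacing $f$ by this limit, we may assume that $f$ has a maximum at $y$.

The Killing field of $f$ and the gradient of $f$ are complete commuting holomorphic vector fields. They generate a holomorphic action $\zeta\mapsto A_\zeta$ of $\C$ on $Z$, where for real $\tau$ the map $A_\tau$ is the gradient flow and $A_{\sqrt{-1}\tau}$ is an isometry fixing $y$. By the Cauchy--Schwarz inequality
\begin{equation}\label{drift}
\dist(z,A_\tau z)\leq\sqrt{|\tau|\cdot(\sup f-\inf f)} .
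\end{equation}
The isometries $A_{\sqrt{-1}\tau}$ lie in a compact group. So by Cartan's linearization theorem there are holomorphic coordinates at $y$ in which
$$
A_\zeta(w_1,\ldots,w_k)=\big(\exp(-a_1\zeta)\,w_1,\ldots,\exp(-a_k\zeta)\,w_k\big).
$$
The $a_j$ are real and not all zero, and they are non-negative since $y$ is a maximum. Let $B$ be a small polydisc in these coordinates.

Fix $t=0$ and number the $s_i$ such that $s_1,\ldots,s_r$ is a complex basis of the normal space at $o$. Let $\Psi$ be the norm of the section $s_1\wedge\cdots\wedge s_r$ of $\det N_0$, and consider
$$
M(\zeta)=\int_{A_\zeta(B)}\Psi^2\cdot\omega_Z^k>0 .
$$
In any holomorphic coordinates the density of $\Psi^2\omega_Z^k$ is the square of the norm of a holomorphic section of $\varphi_0^*K_X^{-1}$. Since $\lambda\leq0$, its logarithm is plurisubharmonic. Pulling back by $A_\zeta$, we have written $M$ as an integral over $B$ of functions of $\zeta$ with subharmonic logarithm. So $\log M$ is subharmonic. As $B$ is invariant under $A_{\sqrt{-1}\tau}$, the function $M$ only depends on the real part of $\zeta$. Hence $\log M(\tau)$ is convex on $\R$.

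Along a geodesic of $Z$ the fields $\partial_i\varphi$ are Jacobi fields of the compact manifold $X$. So $\Psi$ grows at most exponentially with the distance from $o$. The curvature of $Z$ is bounded, and the volume of balls grows at most exponentially as well. Now (\ref{drift}) gives
$$
\log M(\tau)\leq C'\cdot\big(1+\sqrt{|\tau|}\big).
$$
A convex function with this bound is constant. On the other hand, for $\tau\to+\infty$ the sets $A_\tau(B)$ stay in $B$ and their volume tends to zero. So $M(\tau)\to0$, a contradiction.
\end{proof}

\begin{corollary}\label{constant}
The form $F$ does not depend on $z$. For each $t$ the sections $s_1,\ldots,s_{2r}$ form a real basis of $N_t$ at every point of $Z$.
\end{corollary}
\begin{proof}
One has $|F_{ij}|\leq|\partial_i\varphi\wedge\partial_j\varphi|$. By Lemma~\ref{potential} and Proposition~\ref{volume}, the average of $F_{ij}(\cdot,t)$ over any ball in $T$ is a bounded Killing potential, hence constant. Letting the ball shrink to a point gives the first statement. The second one follows, since $F(o,t)$ is non-degenerate.
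\end{proof}

So the normal Hodge structures form a polarized variation of Hodge structures on $Z$, whose real flat sections are the $s(c)$ with $c\in\R^{2r}$. Its Higgs field is described as follows. For a vector $v$ of type $(1,0)$ at $z$, let $\beta_v$ be the $\R$-linear endomorphism of the normal space with
$$
\beta_v(s(c))=\nabla_vs(c)\mbox{ \ \ for all }c\in\R^{2r}.
$$
Let $\rho_Z$ be the Ricci form of $Z$, and put $\eta=\rho_Z-\lambda\,\omega_Z$. This form is $G$-invariant and independent of $t$. Since $\det N_t=\varphi_t^*K_X^{-1}\otimes K_Z$, each nowhere vanishing holomorphic section $\sigma$ of $\det N_t$ satisfies
\begin{equation}\label{det}
\ddbar\log|\sigma|^2=\eta .
\end{equation}

\begin{lemma}\label{curvature}
One has $-\sqrt{-1}\,\eta(v,\bar v)=|\beta_v|^2$. In particular $\eta\geq0$.
\end{lemma}
\begin{proof}
Let $\langle\ ,\ \rangle$ be the Hermitian product on $N_t$, linear in the first argument. For two real flat sections $s$ and $s'$ the function $\langle s,s'\rangle-\langle s',s\rangle$ is constant by Corollary~\ref{constant}. Both sections are holomorphic, so differentiating along $v$ gives
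$$
\langle\beta_vs,s'\rangle=\langle\beta_vs',s\rangle .
$$
In particular $\beta_v$ is antilinear. Extend $v$ to a holomorphic vector field. The curvature of $N_t$ is
$$
R(v,\bar v)s=-\nabla_{\bar v}(\beta_vs)=-(\nabla_{\bar v}\beta_v)s-\beta_v(\nabla_vs)=-(\nabla_{\bar v}\beta_v)s-\beta_v^2s .
$$
Here $R(v,\bar v)$ and $\beta_v^2$ are linear, whereas $\nabla_{\bar v}\beta_v$ is antilinear. So $R(v,\bar v)=-\beta_v^2$. Since $\langle\beta_v^2s,s\rangle=\langle\beta_vs,\beta_vs\rangle$, its trace is $-|\beta_v|^2$. This trace also equals $-v\bar v\log|\sigma|^2$, and we apply (\ref{det}).
\end{proof}

\begin{proposition}\label{parallel}
The sections $s_i$ of $N_t$ are parallel.
\end{proposition}
\begin{proof}
After shrinking $T$, choose vectors $c_1(t),\ldots,c_r(t)\in\R^{2r}$, smooth on the closure of $T$, which span a Lagrangian subspace for $F(t)$. Their images form a complex basis of $N_t$ at each point of $Z$. So $\sigma_t=s(c_1)\wedge\cdots\wedge s(c_r)$ is a nowhere vanishing holomorphic section of $\det N_t$. Its norm is bounded by a constant times $\sum|\partial_{i_1}\varphi\wedge\cdots\wedge\partial_{i_r}\varphi|$. By Proposition~\ref{volume} the smooth function
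$$
u(z)=\frac{1}{{\rm vol}(T)}\int_T\log|\sigma_t(z)|^2\,dt
$$
is bounded from above, and by (\ref{det}) it satisfies $\ddbar\,u=\eta$.

Choose $h_m\in G$ and $y_m\to y$ with $u(h_my_m)\to\sup u$. The functions $u\circ h_m-u$ are pluriharmonic. They are locally uniformly bounded from above, and their values at $y_m$ are bounded from below. By Harnack's inequality a subsequence converges. The corresponding limit $u'$ of the $u\circ h_m$ satisfies $\ddbar\,u'=\eta\geq0$ and has a maximum at $y$. Hence $u'$ is constant and $\eta=0$. Lemma~\ref{curvature} shows that $\beta=0$, for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{splitting}]
On the open set $\varphi(U\times T)$ consider the complex subbundle $\sD=d\varphi(T_Z)$ of rank $k$. It is parallel in the directions tangent to $Z$, since the $\varphi_t$ are totally geodesic. For a vector field $Y$ on $U$, Proposition~\ref{parallel} gives
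$$
\nabla_{\partial_i}\,d\varphi(Y)=\nabla_Y\,\partial_i\varphi=\nabla_Y\xi_i+\nabla_Ys_i=\nabla_Y\xi_i\in\sD .
$$
So $\sD$ is parallel. For an analytic metric the local holonomy group coincides with the restricted holonomy group \cite[II.10]{KN63}. Hence $\sD$ extends to a parallel complex subbundle on $\tX$, and de Rham's theorem gives the decomposition.
\end{proof}

\section{Locally symmetric varieties and arithmeticity}\label{proofs}

We will use the following two results.

\begin{theorem}[\cite{Na90}, \cite{Fr95}]\label{nf}
If $K_X$ is ample, a finite \'etale covering of $X$ is biholomorphic to a product $X_0\times X'$, where $\tX_0$ is a bounded symmetric domain and where the group of biholomorphisms of $\tX'$ is discrete. Either factor may be a point.
\end{theorem}

By the uniqueness of the K\"ahler--Einstein metric this product is isometric. Moreover $\Isom(\tX')$ is discrete. Indeed, no de Rham factor of $\tX'$ is Ricci flat, so none is hyperk\"ahler or flat. Hence there are only finitely many parallel complex structures, and all Killing fields are holomorphic.

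\begin{theorem}[\cite{BFMS23}, \cite{BU23}]\label{ball}
If a compact quotient of the complex ball of dimension $n\geq2$ contains infinitely many maximal geodesic subvarieties, then its fundamental group is arithmetic.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{easy}]
A bounded symmetric domain is homogeneous and contains a totally geodesic disc, which shows i). In ii) the commensurator of the lattice is dense in the identity component of ${\rm Aut}(\tX)$. So the Hecke translates of one geodesic subvariety have dense union.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and of Corollary~\ref{cy}]
By Proposition~\ref{easy}, a) implies b). Assume b). The sets $\Sigma_k$ are closed, so one of them has an interior point. Since $\tX$ is irreducible, Theorem~\ref{splitting} shows that $\Isom(\tX)$ is not discrete.

If $\lambda=0$, then $\tX$ is compact by the theorem of Cheeger and Gromoll, and its Killing fields are parallel by Bochner's theorem (see \cite{Be87}). This contradicts the irreducibility. So $\lambda<0$. In Theorem~\ref{nf} one of the two factors is a point, and it has to be $X'$. This proves a).

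If b) fails, the compact subanalytic set $\Sigma$ has no interior point, so its dimension is at most $2n-1$. Corollary~\ref{cy} is the case $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{shimura}]
By Proposition~\ref{easy}, a) implies b), and b) implies c). Assume c). The closure in question lies in $\Sigma$, so by Theorem~\ref{main} the covering $\tX$ is an irreducible bounded symmetric domain. If its rank is at least two, the lattice is arithmetic by Margulis' theorem \cite{Ma91}. Otherwise $\tX$ is a ball. A finite union of geodesic subvarieties has real dimension at most $2n-2$. So there are infinitely many maximal ones, and Theorem~\ref{ball} applies.
\end{proof}

\begin{proof}[Proof of Addendum~\ref{reducible}]
Let $\tX_1,\ldots,\tX_s$ be the de Rham factors of $\tX'$ in Theorem~\ref{nf}. The cocompact group $\pi_1(X')$ has finite index in the discrete group $\Isom(\tX')$. So it contains a product of subgroups of finite index in the $\Isom(\tX_i)$, and we obtain the decomposition of a finite covering.

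For distinct $i,i'\geq1$ the graphs of the isometries $\tX_i\to\tX_{i'}$, if there are any, map onto finitely many compact immersed submanifolds of $X_i\times X_{i'}$. We remove their preimages from $X$, together with the preimages of the sets $\Sigma(X_i)$ for $i\geq1$. By Theorem~\ref{main} we have removed a nowhere dense compact subanalytic set.

Let $Z$ be a leaf through one of the remaining points. The projections $p_i:Z\to\tX_i$ are affine holomorphic maps, so the pullbacks of the metrics are parallel. Thus $p_i$ is constant or a homothety on each non-flat irreducible de Rham factor of $Z$, the images of different factors are orthogonal, and the image of $p_i$ is totally geodesic. If $i\geq1$ and $p_i$ is not constant, its image is open, since it is not contained in the preimage of $\Sigma(X_i)$. As $\tX_i$ is irreducible, $p_i$ factors through a homothety from one de Rham factor $W_i$ of $Z$ onto $\tX_i$.

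The factor $W_i$ is not locally symmetric, so $p_0$ is constant along it. If $W_i=W_{i'}$ for some $i'\neq i$, then $Z$ lies over the graph of a homothety $\tX_i\to\tX_{i'}$. Both Einstein constants are $\lambda$, so this is an isometry, a case we excluded. Hence $Z$ is a product of the required form.
\end{proof}

\section{Examples outside the range of the main theorem}\label{ex}

In each of the following examples the manifold is covered by geodesic germs, and its universal covering is irreducible and not symmetric.

\begin{example}[Positive Einstein constant]
Let $X$ be the variety of full flags in $\C^3$, with its homogeneous K\"ahler--Einstein metric. Each fibre of $X\to{\mathbb P}^2$ is a component of the fixed locus of a circle in ${\rm SU}(3)$, hence it is totally geodesic. Here $Z={\mathbb P}^1$, and Lemma~\ref{liouville} fails.
\end{example}

\begin{example}[No compact quotient]
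For an integer $p\geq2$ the Thullen domain $\{|z|^2+|w|^{2p}<1\}$ carries a complete K\"ahler--Einstein metric with $\lambda<0$, invariant under all automorphisms \cite{CY80}. The disc $\{z=0\}$ is the fixed locus of an involution, and its translates $\{z={\rm const}\}$ cover the domain.
\end{example}

\begin{example}[No Einstein equation]
Let $X\to Y$ be a Kuga fibre space of abelian surfaces over a compact Shimura curve. Endow $X$ with the sum of the Poincar\'e form of $Y$ and of the fibrewise flat form given by the polarization. The leaves of the flat connection are fixed loci of the isometries of $\tX$ which act as point reflections on the fibres. So they are totally geodesic, and the torsion multisections form a dense set of geodesic subvarieties.

Here $F$ is the polarization and $\beta$ is the Higgs field of the family, which is an isomorphism by the Arakelov equality. The kernel of the Ricci form is the vertical tangent bundle, and it has no non-zero parallel subbundle, since $\beta$ would vanish on it. So $\tX$ is neither reducible nor symmetric. Thus the Kuga fibre spaces of \cite{MVZ12} realize the configuration which Proposition~\ref{parallel} excludes.
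\end{example}

\begin{thebibliography}{MSVZ09}

\bibitem[Au78]{Au78} Aubin, T.: \'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes. Bull. Sci. Math. {\bf 102} (1978), 63--95.

\bibitem[BFMS23]{BFMS23} Bader, U., Fisher, D., Miller, N., Stover, M.: Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds. Invent. Math. {\bf 233} (2023), 169--222.

\bibitem[BKU24]{BKU24} Baldi, G., Klingler, B., Ullmo, E.: On the distribution of the Hodge locus. Invent. Math. {\bf 235} (2024), 441--487.

\bibitem[BU23]{BU23} Baldi, G., Ullmo, E.: Special subvarieties of non-arithmetic ball quotients and Hodge theory. Ann. of Math. {\bf 197} (2023), 159--220.

\bibitem[Be87]{Be87} Besse, A.: Einstein manifolds. Springer, 1987.

\bibitem[BM88]{BM88} Bierstone, E., Milman, P.: Semianalytic and subanalytic sets. Publ. Math. IH\'ES {\bf 67} (1988), 5--42.

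\bibitem[BH83]{BH83} Blumenthal, R., Hebda, J.: De Rham decomposition theorems for foliated manifolds. Ann. Inst. Fourier {\bf 33} (1983), 183--198.

\bibitem[Ca53]{Ca53} Calabi, E.: Isometric imbedding of complex manifolds. Ann. of Math. {\bf 58} (1953), 1--23.

\bibitem[CY80]{CY80} Cheng, S.Y., Yau, S.T.: On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation. Comm. Pure Appl. Math. {\bf 33} (1980), 507--544.

\bibitem[CU03]{CU03} Clozel, L., Ullmo, E.: Correspondances modulaires et mesures invariantes. J. Reine Angew. Math. {\bf 558} (2003), 47--83.

\bibitem[CU05]{CU05} Clozel, L., Ullmo, E.: \'Equidistribution de sous-vari\'et\'es sp\'eciales. Ann. of Math. {\bf 161} (2005), 1571--1588.

\bibitem[CO09]{CO09} Console, S., Olmos, C.: Curvature invariants, Killing vector fields, connections and cohomogeneity. Proc. Amer. Math. Soc. {\bf 137} (2009), 1069--1072.

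\bibitem[FFL24]{FFL24} Filip, S., Fisher, D., Lowe, B.: Finiteness of totally geodesic hypersurfaces. arXiv:2408.03430.

\bibitem[Fr95]{Fr95} Frankel, S.: Locally symmetric and rigid factors for complex manifolds via harmonic maps. Ann. of Math. {\bf 141} (1995), 285--300.

\bibitem[HLZZ26]{HLZZ26} Hu, T., Li, Y., Zhang, R., Zuo, K.: A characterization of Teichm\"uller totally geodesic subvarieties and finiteness of Weil--Petersson totally geodesic subvarieties in ${\mathcal M}_{g,n}$. arXiv:2612.24495.

\bibitem[KN63]{KN63} Kobayashi, S., Nomizu, K.: Foundations of differential geometry I. Interscience, 1963.

\bibitem[Ma91]{Ma91} Margulis, G.: Discrete subgroups of semisimple Lie groups. Springer, 1991.

\bibitem[Mk12]{Mk12} Mok, N.: Extension of germs of holomorphic isometries up to normalizing constants with respect to the Bergman metric. J. Eur. Math. Soc. {\bf 14} (2012), 1617--1656.

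\bibitem[MVZ12]{MVZ12} M\"oller, M., Viehweg, E., Zuo, K.: Stability of Hodge bundles and a numerical characterization of Shimura varieties. J. Differential Geom. {\bf 92} (2012), 71--151. arXiv:0706.3462.

\bibitem[Mo98]{Mo98} Moonen, B.: Linearity properties of Shimura varieties I. J. Algebraic Geom. {\bf 7} (1998), 539--567.

\bibitem[MSVZ09]{MSVZ09} M\"uller-Stach, S., Viehweg, E., Zuo, K.: Relative proportionality for subvarieties of moduli spaces of K3 and abelian surfaces. Pure Appl. Math. Q. {\bf 5} (2009), 1161--1199.

\bibitem[Na90]{Na90} Nadel, A.: Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle. Ann. of Math. {\bf 132} (1990), 193--211.

\bibitem[Si60]{Si60} Singer, I.M.: Infinitesimally homogeneous spaces. Comm. Pure Appl. Math. {\bf 13} (1960), 685--697.

\bibitem[VZ04]{VZ04} Viehweg, E., Zuo, K.: A characterization of certain Shimura curves in the moduli stack of abelian varieties. J. Differential Geom. {\bf 66} (2004), 233--287.

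\bibitem[Ya78]{Ya78} Yau, S.T.: On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I. Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

\bibitem[YC04]{YC04} Yomdin, Y., Comte, G.: Tame geometry with application in smooth analysis. Lecture Notes in Math. {\bf 1834}, Springer, 2004.

\end{thebibliography}
\end{document}
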